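\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newenvironment{proof}{\noindent {\bf Proof }}
{\hfill $\bullet$ \vspace{0.25cm}}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\sA{{\mathsf A}}
\def\sB{{\mathsf B}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{\indent Proposition}
\newtheorem{rem}{\indent Remark}
\newtheorem{lem}{\indent Lemma}
\newtheorem{defin}{\indent Definition}
\newtheorem{cor}{\indent Corollary}

\title{Logarithmic Sobolev inequalities for commuting quantum spin systems
and thermalization of non-Abelian quantum double models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the Davies dynamics of quantum spin systems with commuting finite
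range interactions, in any dimension. We prove that weak spatial mixing at
all inverse temperatures up to $\beta$ implies a logarithmic Sobolev
inequality, and hence a modified one, with a constant independent of the
volume. The hypothesis holds for every $\beta$ in Kitaev's quantum double
model of an arbitrary finite group. The non-Abelian models therefore
thermalize in logarithmic time at every positive temperature. The hypothesis
also follows from a uniform local spectral gap, and for translation invariant
models it is necessary. The proof represents a change of temperature by a
convex combination of finite range updates.
\end{abstract}

\section{Introduction}

Take a quantum spin system whose interaction terms commute, and couple every
spin weakly to a heat bath. Suppose that in equilibrium distant boundary
conditions have little effect on local observables. Does the system then lose
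relative entropy at a rate independent of its size? In particular, is this so
at every temperature for the quantum double model of Kitaev (2003) built on a
non-Abelian group? We answer both questions positively. For the first one we
assume the insensitivity to boundary conditions at the given temperature and
at all higher ones.

The evolution we consider is the Davies semigroup. Exponential decay of the
relative entropy along it is called a modified logarithmic Sobolev inequality
(MLSI). A volume independent MLSI gives a mixing time logarithmic in the
volume, whereas a spectral gap only gives a linear bound. We prove the
logarithmic Sobolev inequality (LSI), which is stronger than the MLSI.

The obstacle is that the classical proofs condition on a boundary
configuration and modify it one spin at a time. For a commuting quantum
Hamiltonian the boundary conditions of a region are the irreducible
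representations of an algebra, and there is no evident way to connect them by
local moves. We start instead at infinite temperature and cool the system.
Cooling multiplies the state by $e^{-\varepsilon H}$ and normalizes it, which
is neither a local nor a linear operation. We show that its infinitesimal
effect on the Gibbs state is reproduced by a convex combination of finite
range quantum channels.

Theorem \ref{theo:main} states that weak spatial mixing on an interval
$[0,\beta]$ of inverse temperatures implies a uniform LSI on that interval.
No smallness of $\beta$ is required. Theorem \ref{theo:double} applies this
to all quantum double models. Theorem \ref{theo:gap} derives the LSI from a
uniform local spectral gap on $[0,\beta]$. Theorem \ref{theo:equiv} shows
that for translation invariant models weak spatial mixing, the LSI, the MLSI
and rapid mixing are equivalent on such intervals.

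For classical spins, results of this kind go back to Stroock and
Zegarli\'nski (1992). For commuting quantum systems, Kastoryano and Brand\~ao
(2016) characterized the spectral gap by a clustering property and left open
the passage to logarithmic Sobolev inequalities. A uniform MLSI was later
obtained for commuting chains and, under a gap condition, for two-body
commuting interactions (Kochanowski et al.\ 2025). It is also known for CSS
codes under a Dobrushin--Shlosman condition (Stengele et al.\ 2025) and for
Abelian quantum doubles at all temperatures (Stengele et al.\ 2026). Without
assuming commutativity, Chen, Ding and Lu (2026) proved a uniform LSI for
chains, and in any dimension at sufficiently high temperature; see also Gao,
Guo and Wang (2026) for chains. For non-Abelian quantum doubles at low
temperature, the best result we know of is the spectral gap of Lucia,
P\'erez-Garc\'\i a and P\'erez-Hern\'andez (2023).

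Our starting point is the method of Galves, L\"ocherbach and Orlandi (2010),
which has its roots in Kalikow (1990). They telescope an infinite range flip
rate over its finite range approximations and read the result as an update
of random finite range. We do this for the derivative of the Gibbs state with
respect to the inverse temperature. Several other ideas are borrowed. Carrying
an LSI along a path of temperatures is the strategy of Chen, Ding and Lu
(2026). Local channels connecting Gibbs states appear in Ma, Khemani and Sang
(2025). Yin and Khemani (2026) deduce a spectral gap from a quasi-local
unitary relating the square root of the Gibbs state to a product vector, and
Proposition \ref{prop:forms} is in the same spirit. Its relative bounds follow
Bravyi, Hastings and Michalakis (2010) and Michalakis and Zwolak (2013). The
passage from hypercontractivity to an LSI is due to Gross (1975), and in the
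quantum case to Olkiewicz and Zegarli\'nski (1999).

Section 2 contains the definitions and the two main theorems. Section 3
constructs the cooling dynamics, whose convex decomposition is Theorem
\ref{theo:dec}. Section 4.1 compares the quadratic forms attached to this
dynamics, and Section 4.2 uses it to transport hypercontractivity. The main
theorems are proved in Section 5. Section 6 discusses the spectral gap and
the necessity of our hypothesis.

\section{Definitions and main results}

Let $\Lambda$ be a finite set with an integer valued metric. We write
$B_x(r)$ for the closed ball of radius $r$ around $x$ and assume that
$|B_x(r)|\le D_0(1+r)^d$. Each site carries the space $\C^q$. For
$S\subset\Lambda$, let $\cA(S)$ be the algebra of operators acting on $S$,
and let $E_S:\cA(\Lambda)\to\cA(\Lambda\setminus S)$ be the normalized
partial trace. The operator norm is $\|\cdot\|$ and the Schatten norms are
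$\|\cdot\|_p$. The relative entropy is
$D(\rho\|\sigma)=\tr\rho(\log\rho-\log\sigma)$.

\begin{defin}
A commuting Hamiltonian is a sum $H=\sum_{x\in\Lambda}h_x$ of mutually
commuting self-adjoint operators $h_x\in\cA(B_x(1))$ with $\|h_x\|\le1$. Its
Gibbs state at inverse temperature $s$ is $\sigma_s=e^{-sH}/\tr e^{-sH}$.
\end{defin}

Any bounded commuting interaction of finite range on a box or a torus takes
this form after rescaling the metric and the energy.

Fix $\beta>0$ and finitely many self-adjoint $q\times q$ matrices $V^a$ which
generate the full matrix algebra. Let $V^a_x$ be the copy of $V^a$ at site
$x$, and write
$$ e^{itH}V_x^ae^{-itH}=\sum_\omega e^{it\omega}V_x^a(\omega). $$
Only the terms $h_y$ with $y\in B_x(1)$ contribute to the left side. Hence
$V_x^a(\omega)\in\cA(B_x(2))$, and the frequencies $\omega$ are bounded in
number and in size. For these frequencies and $s\in[0,\beta]$, fix rates with
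$\gamma_s(\omega)=e^{-s\omega}\gamma_s(-\omega)$ and
$0<\gamma_-\le\gamma_s(\omega)\le\gamma_+$. Writing $V$ for $V_x^a(\omega)$,
the Davies generator and its Dirichlet form are
\begin{align}
\cL_s\rho&=\sum_{x,a,\omega}\gamma_s(\omega)
 \Big(V\rho V^*-\tfrac12\{V^*V,\rho\}\Big),\label{eq:davies}\\
\cE_s(\psi)&=\frac12\sum_{x,a,\omega}\gamma_s(\omega)e^{s\omega/2}\,
 \big\|e^{-s\omega/4}V\psi-e^{s\omega/4}\psi V\big\|_2^2 .\label{eq:form}
\end{align}
Thus $\cE_s$ is the quadratic form of $-\Gamma_s^{-1}\cL_s\Gamma_s$, where
$\Gamma_s\psi=\sigma_s^{1/4}\psi\sigma_s^{1/4}$.

A sequence $w(r)\ge0$ is called rapidly decreasing if $(1+r)^kw(r)$ is
bounded for every $k$.

\begin{defin}
The Hamiltonian $H$ has weak spatial mixing on $[0,\beta]$, with a rapidly
decreasing rate $\delta$, if
\begin{equation}\label{eq:wsm}
\left|\frac{\tr(\sigma_sYO)}{\tr(\sigma_sY)}-\tr(\sigma_sO)\right|
\le\delta(r)\,\|O\|
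\end{equation}
for all $s\in[0,\beta]$, $x\in\Lambda$, $r\ge1$, $O\in\cA(B_x(r))$ and all
nonzero $Y\ge0$ in $\cA(\Lambda\setminus B_x(2r))$.
\end{defin}

For a classical system this says that the spins outside $B_x(2r)$ have little
influence on the law of the spins in $B_x(r)$. We can now state the general
result.

\begin{theo}\label{theo:main}
Let $H$ be a commuting Hamiltonian with weak spatial mixing on $[0,\beta]$.
There is $\alpha>0$, depending only on $D_0,d,q,\beta,\delta,(V^a)$ and
$\gamma_\pm$, such that the following holds for all $s\in[0,\beta]$ and all
states $\rho$.
\begin{enumerate}
\item The logarithmic Sobolev inequality:
\begin{equation}\label{eq:lsi}
\alpha\,D(\rho\|\sigma_s)\le\cE_s(\rho^{1/2}).
\end{equation}
\item The modified logarithmic Sobolev inequality: for all $t\ge0$,
\begin{equation}\label{eq:mlsi}
D(e^{t\cL_s}\rho\|\sigma_s)\le e^{-4\alpha t}D(\rho\|\sigma_s).
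\end{equation}
In particular,
\begin{equation}\label{eq:mix}
\|e^{t\cL_s}\rho-\sigma_s\|_1\le
\big(2|\Lambda|(\log q+2\beta)\big)^{1/2}e^{-2\alpha t}.
\end{equation}
\end{enumerate}
\end{theo}

We next recall the quantum double model of a finite group $G$. Every oriented
edge $e$ of the square lattice $(\Z/L\Z)^2$, $L\ge3$, carries a space with
orthonormal basis $\{|z_e\rangle:z_e\in G\}$. A gauge transformation $(k_v)$,
indexed by the vertices, replaces $z_e$ by $k_vz_ek_{v'}^{-1}$ when $e$ goes
from $v$ to $v'$. The star operator $\sA_v$ is the average of the $|G|$ gauge
transformations that are trivial off $v$. The plaquette operator $\sB_p$
projects on the configurations with trivial holonomy around $p$. These are
commuting projections, and
$$ H=-\frac12\sum_v\sA_v-\frac12\sum_p\sB_p .$$
We regard the two edges leaving a vertex to the east and to the north as one
site, and use the sup-metric. Then $H$ is a commuting Hamiltonian with
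$q=|G|^2$.

\begin{theo}\label{theo:double}
For every finite group $G$ and every $\beta<\infty$, the quantum double model
satisfies \eqref{eq:lsi}, \eqref{eq:mlsi} and \eqref{eq:mix} for all
$s\in[0,\beta]$, with a constant $\alpha>0$ independent of $L$. Its mixing
time is therefore $O(\log L)$.
\end{theo}

\begin{rem}
The matrices $V^a$ need only generate the algebra of a site. This includes
the usual choice in which every edge is coupled to its own bath.
\end{rem}

Until the end of the proof of Theorem \ref{theo:main} we assume
\eqref{eq:wsm}. Constants $C$ and rapidly decreasing sequences $w$ may change
from line to line. They depend only on the data listed in that theorem, and
never on $\Lambda$, $x$ or $s$. A prime denotes the derivative in $s$, and we
often omit the index $s$.

\section{Cooling dynamics}

Let $\cH$ be the space $\cA(\Lambda)$ with the scalar product
$\langle\psi,\xi\rangle=\tr\psi^*\xi$. It is a tensor product over the sites.
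An operator on $\cH$ is supported in $S$ if it acts only on the factors in
$S$. It then commutes with left and right multiplication by
$\cA(\Lambda\setminus S)$. Put $\phi_s=\sigma_s^{1/2}$, a unit vector of
$\cH$.

We first describe conditioning outside a ball. For $x\in\Lambda$ and $r\ge0$,
let $\cM_{x,r}$ be the $*$-algebra generated by $\cA(B_x(r))$ and the terms
$h_y$, $y\in B_x(r+1)$. Let $H_{x,r}$ be the sum of these terms, and let
$\cN_{x,r}$ be the commutant of $\cM_{x,r}$. All the other terms of $H$ lie
in $\cN_{x,r}$, and
\begin{equation}\label{eq:incl}
\cM_{x,r}\subset\cA(B_x(r+2)),\qquad
\cA(\Lambda\setminus B_x(r+2))\subset\cN_{x,r}\subset
\cA(\Lambda\setminus B_x(r)).
\end{equation}
We drop the indices $x,r$ when they are fixed.

Let $\tau(Y)$ be the Haar average of $bYb^*$ over the unitaries $b\in\cM$.
This is a channel (a completely positive trace preserving map) and the
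orthogonal projection of $\cH$ onto $\cN$. It commutes with left and right
multiplication by $\cN$, satisfies $\tau(bY)=\tau(Yb)$ for $b\in\cM$, and
maps $\cM$ onto the centre $\cM\cap\cN$. Elements of the centre commute with
every $h_y$. Define
$$ g=e^{-sH_{x,r}}\,\tau(e^{-sH_{x,r}})^{-1}\in\cM .$$
Then $g>0$, $\tau(g)=1$ and $\sigma=g\,\tau(\sigma)$. The map
$\iota:\cN\to\cH$, $\iota n=g^{1/2}n$, is an isometry, so
$$ \Pi_{x,r}\psi=\iota\iota^*\psi=g^{1/2}\tau(g^{1/2}\psi) $$
is an orthogonal projection. It is supported in $B_x(r+2)$, and its range is
\begin{equation}\label{eq:range}
g^{1/2}\cN=\cN\phi=\Gamma\cN .
\end{equation}
Hence $\Pi_{x,r}$ decreases with $r$, and it is the projection on $\C\phi$
once $B_x(r)=\Lambda$. Since
$(g^{1/2})'=-\frac12(H_{x,r}-\tau(gH_{x,r}))g^{1/2}$, we also have
\begin{equation}\label{eq:piprime}
\|\Pi_{x,r}'\|\le2\|H_{x,r}\|\le C(1+r)^d .
\end{equation}

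Now we telescope $h_x$ over its conditional means. Put
$$ m_{x,-1}=h_x,\qquad m_{x,r}=\tau_{x,r}(g_{x,r}h_x),\qquad
u_{x,r}=m_{x,r-1}-m_{x,r}\quad(r\ge0). $$
The operator $u_{x,r}$ is self-adjoint, belongs to $\cM_{x,r}$ and commutes
with every $h_y$. It therefore commutes with $g_{x,r}$ and with $\sigma$. We
have $m_{x,r}\phi=\Pi_{x,r}(h_x\phi)$ and the projections are nested, so
$\Pi_{x,r}(u_{x,r}\phi)=0$. This gives the first of the identities
\begin{equation}\label{eq:tele}
\tau_{x,r}(g_{x,r}u_{x,r})=0,\qquad
\sum_{r\ge0}u_{x,r}=h_x-\tr(\sigma h_x).
\end{equation}
The second holds because $m_{x,r}=\tr(\sigma h_x)$ for large $r$.

\begin{theo}\label{theo:dec}
There is a rapidly decreasing sequence $\lambda(r)>0$, independent of
$\Lambda$, $x$ and $s$, with the following properties.
\begin{enumerate}
\item $\|u_{x,r}\|+\|u_{x,r}'\|\le\lambda(r)$.
\item The map
$$\Psi_{x,r}(\rho)=\Big(1-\frac{u_{x,r}}{\lambda(r)}\Big)\,
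g_{x,r}\,\tau_{x,r}(\rho)$$
is a channel acting on $B_x(r+2)$.
\item For $s\in[0,\beta]$,
\begin{equation}\label{eq:dec}
\sigma_s'=\sum_{x\in\Lambda}\sum_{r\ge0}\lambda(r)
\big[\Psi_{x,r}(\sigma_s)-\sigma_s\big].
\end{equation}
\end{enumerate}
\end{theo}

\begin{proof}
Let $P$ run over the minimal projections of the centre of $\cM_{x,r}$. Then
$m_{x,r}=\sum_Pm(P)P$, where
$$ m(P)=\frac{\tr(Pe^{-sH_{x,r}}h_x)}{\tr(Pe^{-sH_{x,r}})}
=\frac{\tr(\sigma Ph_x)}{\tr(\sigma P)} .$$
By \eqref{eq:incl}, $P$ acts outside $B_x(r)$. So \eqref{eq:wsm} gives
$\|m_{x,r}-\tr(\sigma h_x)\|\le\delta(\lfloor r/2\rfloor)$ for $r\ge2$.
Hence $\|u_{x,r}\|\le w(r)$, and we may take $w>0$.

The second derivative of $m(P)$ is a joint cumulant of the commuting
observables $h_x,H_{x,r},H_{x,r}$. Thus $\|u_{x,r}''\|\le C(1+r)^{2d}$. By
Taylor's formula on $[0,\beta]$,
$$ \|u_{x,r}'\|\le2w(r)/\eta+C\eta(1+r)^{2d}\qquad(0<\eta\le\beta/2). $$
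The choice $\eta=\min(\beta/2,w(r)^{1/2})$ proves item 1.

For item 2, put $b=((1-u/\lambda(r))g)^{1/2}\in\cM$. Then
$\Psi(\rho)=b\,\tau(\rho)\,b$ is completely positive. It preserves the trace
because $\tau(b^2)=1$ by \eqref{eq:tele}.

Finally, $\lambda(r)[\Psi_{x,r}(\sigma)-\sigma]=-u_{x,r}\sigma$. By
\eqref{eq:tele} these terms add up to $-(H-\tr(\sigma H))\sigma=\sigma'$,
which is item 3.
\end{proof}

With $M=\sum_r\lambda(r)$, formula \eqref{eq:dec} describes the following
process, in which $s$ plays the role of time. Each site has a Poisson clock
of rate $M$. When the clock at $x$ rings, a range $r$ is drawn with
probability $\lambda(r)/M$ and the channel $\Psi_{x,r}$ is applied. The
averaged evolution is the family of channels solving
$$ \Phi_s'=\sum_{x,r}\lambda(r)(\Psi_{x,r}-1)\,\Phi_s,\qquad\Phi_0=1 .$$
By \eqref{eq:dec}, $\Phi_s(\sigma_0)=\sigma_s$ exactly.

\begin{rem}
Galves, L\"ocherbach and Orlandi (2010) run their process from the infinite
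past. They need the mean size of an update to be less than one, so that the
backward exploration dies out. Our process runs for a finite time, and we
only need a bound on the spread of information. This is why no high
temperature condition appears.
\end{rem}

We now move the process to $\cH$. Put $T_s=\Gamma_s^{-1}\Phi_s\Gamma_0$ and
$J_{x,r}\psi=\frac12(u_{x,r}\psi+\psi u_{x,r})$, and define
$$ X_{x,r}=\tfrac12[\Pi_{x,r},J_{x,r}],\qquad
K_{x,r}=(1-\Pi_{x,r})\big(\lambda(r)-\tfrac12J_{x,r}\big)(1-\Pi_{x,r}). $$
Both are supported in $B_x(r+2)$. Let $X_s$ and $K_s$ be their sums over $x$
and $r$, and let $Q_r=\sum_x(1-\Pi_{x,r})$.

\begin{cor}\label{cor:gen}
We have $T_s'=(X_s-K_s)T_s$, $X_s^*=-X_s$, $X_s\phi_s=\phi_s'$ and
\begin{equation}\label{eq:KQ}
\frac12\sum_r\lambda(r)Q_r\le K_s\le\frac32\sum_r\lambda(r)Q_r .
\end{equation}
\end{cor}

\begin{proof}
On the range of $\Pi$, the operator $J$ is left multiplication by $u$. Hence
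$\Pi J\Pi=0$ by \eqref{eq:tele}. From $\sigma=g\tau(\sigma)$ we get
$\Gamma^{-1}\Psi\Gamma=(1-J/\lambda)\Pi$. Also
$(\Gamma^{-1})'=\frac12\sum_{x,r}J_{x,r}\Gamma^{-1}$. The contribution of
$(x,r)$ to $T'T^{-1}$ is therefore
$$ \tfrac12J-\lambda(1-\Pi)-J\Pi=X_{x,r}-K_{x,r}. $$
Next, $X_{x,r}\phi=-\frac12u_{x,r}\phi$, and these vectors add up to $\phi'$.
Since $J$ is self-adjoint with $\|J\|\le\lambda$, the other claims follow.
\end{proof}

\section{Transport along the cooling dynamics}

\subsection{Comparison of quadratic forms}

Let $U_s$ be the unitary solution of $U_s'=X_sU_s$, $U_0=1$. Then
$U_s\phi_0=\phi_s$. The norms $\|X_{x,r}\|\le\lambda(r)$ decrease rapidly, so
the Lieb--Robinson bound applies with every polynomial decay function
(Nachtergaele, Sims and Young 2019, Theorem 3.1). After Haar averaging
outside a ball, it takes the following form.

\medskip\noindent
{\bf (LR)} {\it If $W$ is supported in $B_x(r)$ and $\ell\ge0$, then
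$U_sWU_s^*$ and $U_s^*WU_s$ are each within $(1+r)^dw(\ell)\|W\|$ of an
operator supported in $B_x(r+\ell)$.}
\medskip

The operators $n_x=1-E_{\{x\}}$ are commuting one-site projections on $\cH$.
Their common kernel is spanned by the product vector $\phi_0$. Put
$$ N_0=\sum_xn_x,\qquad N_s=U_sN_0U_s^* .$$

\begin{prop}\label{prop:forms}
There is a constant $r_0$ such that, for all $s\in[0,\beta]$,
\begin{equation}\label{eq:compare}
C^{-1}N_s\le K_s\le CN_s,\qquad N_s\le CQ_{r_0},
\end{equation}
and
\begin{equation}\label{eq:monotone}
K_s'-[X_s,K_s]\ge-CK_s .
\end{equation}
\end{prop}

We need two lemmas.

\begin{lem}\label{lem:nested}
Let $1=P_{-1}\ge P_0\ge P_1\ge\cdots$ be projections, eventually equal to the
projection on a vector $\xi$. Let $W$ be self-adjoint, with $W\xi=0$ and
$\|WP_k\|\le a_k$ for $k\ge-1$. Then
$$ \pm W\le\sum_{k\ge0}b_k(1-P_k),\qquad
b_k=(k+1)a_{k-1}+\sum_{j\ge k}a_j .$$
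\end{lem}

\begin{proof}
The projections $\Delta_k=P_{k-1}-P_k$ add up to the projection on
$\xi^\perp$, and $\|\Delta_kW\Delta_j\|\le a_{\max(j,k)-1}$. Hence
$$ |\langle\psi,W\psi\rangle|
\le\sum_{j,k\ge0}a_{\max(j,k)-1}\|\Delta_j\psi\|_2\|\Delta_k\psi\|_2
\le\sum_kb_k\|\Delta_k\psi\|_2^2 .$$
It remains to note that $\Delta_k\le1-P_k$.
\end{proof}

Call an operator $W$ on $\cH$ almost local at $x$ if $\|W\|\le C$ and, for
every $r$, it is within $w(r)$ of an operator supported in $B_x(r)$.

\begin{lem}\label{lem:local}
For each $x$, let $W_x$ be self-adjoint and almost local at $x$, with
$W_x\phi=0$. Then $\pm\sum_xW_x\le\sum_rw(r)Q_r$ for some rapidly decreasing
$w$.
\end{lem}

\begin{proof}
First let $W$ be any operator supported in $B_x(r)$. It commutes with left
and right multiplication by $\cN=\cN_{x,r}$, and so does
$\iota^*W\iota:\cN\to\cN$. The latter is therefore multiplication by an
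element $c$ of the centre, with $\|c\|\le\|W\|$. Thus $c\in\cA(B_x(r+2))$,
and $\langle\psi,W\psi\rangle=\langle\psi,c\psi\rangle$ on the range of
$\Pi_{x,r}$.

Let $k\ge2r+4$. By \eqref{eq:range}, a unit vector in the range of
$\Pi_{x,k}$ has the form $\psi=n\phi$, where $n$ acts outside $B_x(2r+4)$.
Then $\langle\psi,c\psi\rangle=\tr(\sigma n^*nc)$ and $\tr(\sigma n^*n)=1$.
So \eqref{eq:wsm} gives
\begin{equation}\label{eq:ltqo}
|\langle\psi,W\psi\rangle-\langle\phi,W\phi\rangle|\le\delta(r+2)\|W\| .
\end{equation}

Now take $\widetilde W$ supported in $B_x(r)$ with
$\|W_x-\widetilde W\|\le w(r)$. Then $\|\widetilde W\phi\|_2\le w(r)$.
Applying \eqref{eq:ltqo} to $\widetilde W^*\widetilde W$, we obtain
$$ \|W_x\Pi_{x,k}\|\le w(r)+\big(w(r)^2+C\delta(r+2)\big)^{1/2}
\qquad(k\ge2r+4). $$
Hence $\|W_x\Pi_{x,k}\|$ decreases rapidly in $k$. Apply Lemma
\ref{lem:nested} with $P_k=\Pi_{x,k}$ and sum over $x$.
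\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:forms}.}
We begin with the polynomial bound
\begin{equation}\label{eq:poly}
Q_r\le C(1+r)^{2d+3}N_s .
\end{equation}
The projection $W=U_s^*(1-\Pi_{x,r})U_s$ annihilates $\phi_0$. Let
$P_k=\prod_{y\in B_x(k)}(1-n_y)$. If $\widetilde W$ is supported in $B_x(k)$,
then $\|\widetilde WP_k\|=\|\widetilde W\phi_0\|_2$, because $\phi_0$ is a
product vector. Hence $\|WP_k\|\le2\|W-\widetilde W\|$. We use (LR) for
$k\ge r+2$ and the bound $\|W\|\le1$ for smaller $k$. This gives
$$ \|WP_k\|\le C(1+r)^{2d+3}(2+k)^{-d-3}\qquad(k\ge-1). $$
By Lemma \ref{lem:nested},
$$ W\le C(1+r)^{2d+3}\sum_{k\ge0}(1+k)^{-d-2}\sum_{y\in B_x(k)}n_y .$$
Summing over $x$ and conjugating by $U_s$ proves \eqref{eq:poly}.

In the other direction, $U_sn_xU_s^*$ annihilates $\phi_s$ and is almost
local at $x$ by (LR). So $N_s\le\sum_rw(r)Q_r$ by Lemma \ref{lem:local}. By
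\eqref{eq:poly} we can fix $r_0$ such that the terms with $r>r_0$ contribute
at most $N_s/2$. Since $Q_r$ increases with $r$, we get $N_s\le CQ_{r_0}$.
Together with \eqref{eq:KQ}, \eqref{eq:poly} and $\lambda(r_0)>0$, this
proves \eqref{eq:compare}.

To prove \eqref{eq:monotone}, put $K_x=\sum_rK_{x,r}$ and
$W_x=K_x'-[X,K_x]$, which is self-adjoint. Differentiating $K_x\phi=0$ gives
$K_x'\phi=-K_xX\phi$, that is, $W_x\phi=0$. The operator $K_x'$ is almost
local at $x$ by \eqref{eq:piprime} and item 1 of Theorem \ref{theo:dec}. The
commutator $[X_{y,k},K_{x,r}]$ vanishes unless $y\in B_x(r+k+4)$. In that
case it is supported in $B_x(r+2k+6)$ and has norm at most
$3\lambda(k)\lambda(r)$. Hence $W_x$ is almost local at $x$. Lemma
\ref{lem:local}, \eqref{eq:poly} and \eqref{eq:compare} now give
$\pm\sum_xW_x\le CK_s$.
{\hfill $\bullet$ \vspace{0.25cm}}

\subsection{Hypercontractivity}

Define $\|\psi\|_{4,s}=\|\sigma_s^{-1/8}\psi\,\sigma_s^{-1/8}\|_4$. We use
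two known facts.

The first is the contraction behind the data processing inequality for
sandwiched R\'enyi divergences (Beigi 2013). If $\Phi$ is a channel and the
states $\sigma$ and $\Phi(\sigma)$ are invertible, then for every matrix $Y$,
$$ \|\Phi(\sigma)^{-3/8}\Phi(Y)\Phi(\sigma)^{-3/8}\|_4
\le\|\sigma^{-3/8}Y\sigma^{-3/8}\|_4 .$$
For the cooling dynamics this reads
\begin{equation}\label{eq:dp}
\|T_s\psi\|_{4,s}\le\|\psi\|_{4,0}.
\end{equation}

The second is Furuta's inequality for the chaotic order (Fujii, Furuta and
Kamei 1993). If $P,Q$ are positive definite and $\log P\ge\log Q$, then
$(Q^{b}P^aQ^{b})^{2b/(a+2b)}\ge Q^{2b}$ for all $a,b>0$. Take $P=R^{1/a}$ and
$Q=e^{-A}$, and use the operator monotonicity of the logarithm. We obtain,
for $R$ positive definite and $A$ self-adjoint,
\begin{equation}\label{eq:furuta}
-\log R\le aA\quad\Longrightarrow\quad
-\log\big(e^{-bA}Re^{-bA}\big)\le(a+2b)A .
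\end{equation}

\begin{prop}\label{prop:hyper}
For each $s\in[0,\beta]$ there is a self-adjoint operator $Z_s$ on $\cH$ such
that $Z_s\le CK_s$ and
$$ \|e^{-Z_s}\psi\|_{4,s}\le\|\psi\|_2\qquad\mbox{for all }\psi\in\cH .$$
\end{prop}

\begin{proof}
Let $t_0=\log(2q)$. We first recall why
\begin{equation}\label{eq:bonami}
\|e^{-t_0N_0}\psi\|_{4,0}\le\|\psi\|_2 ,
\end{equation}
following Bonami's induction on the number of sites. Write $|\cdot|_p$ for
the Schatten norms of the normalized trace. The claim is that
$|e^{-t_0N_0}f|_4\le|f|_2$ for all $f$.

Expand $f=1\otimes f_0+\sum_{j=1}^{q^2-1}b_j\otimes f_j$, where the $b_j$ are
orthonormal traceless unitaries on the first site. Let $F_0$ and $F_1$ be the
images of $1\otimes f_0$ and of the remaining sum. By induction,
$$ a:=|F_0|_4\le|f_0|_2,\qquad
b:=|F_1|_4\le\frac1{2q}\sum_{j\ge1}|f_j|_2
\le\frac12\Big(\sum_{j\ge1}|f_j|_2^2\Big)^{1/2}. $$
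In the expansion of $|F_0+F_1|_4^4$, the terms with exactly one factor $F_1$
or $F_1^*$ vanish. H\"older's inequality then gives
$$ |F_0+F_1|_4^4\le a^4+6a^2b^2+4ab^3+b^4\le(a^2+4b^2)^2\le|f|_2^4 .$$

Now put $S=T_se^{-t_0N_0}$ and $Z_s=-\frac12\log(SS^*)$. By the polar
decomposition, $e^{-Z_s}$ is $S$ multiplied on the right by a unitary. So
\eqref{eq:dp} and \eqref{eq:bonami} give the norm bound.

It remains to bound $Z_s$. Let $\widetilde K_t=U_t^*K_tU_t$. By
\eqref{eq:monotone}, $\widetilde K_t'\ge-C_1\widetilde K_t$ for some constant
$C_1\ge0$. So the nonnegative operators $A_t=e^{C_1t}\widetilde K_t$ increase
with $t$. By Corollary \ref{cor:gen},
$(U_t^*T_t)'=-\widetilde K_tU_t^*T_t$. Consequently
$$ U_s^*SS^*U_s=\lim_{n\to\infty}R_n ,$$
where for each $n$ we set $s_j=js/n$, $\varepsilon_j=e^{-C_1s_j}s/n$ and
$$ R_0=e^{-2t_0N_0},\qquad
R_j=e^{-\varepsilon_jA_{s_j}}R_{j-1}e^{-\varepsilon_jA_{s_j}}
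\quad(1\le j\le n). $$
By \eqref{eq:compare}, $-\log R_0\le C_2A_0$ for some constant $C_2>0$. Since
$A_{s_{j-1}}\le A_{s_j}$, induction with \eqref{eq:furuta} yields
$-\log R_j\le(C_2+2s_j)A_{s_j}$. Taking $j=n$ and letting $n\to\infty$, we
get $2Z_s\le(C_2+2\beta)e^{C_1\beta}K_s$.
\end{proof}

\section{Proof of Theorems \ref{theo:main} and \ref{theo:double}}

We first compare blocks of bounded size with the Davies form.

\begin{lem}\label{lem:davies}
For all $\psi\in\cH$, $\langle\psi,Q_{r_0}\psi\rangle\le C\cE_s(\psi)$.
\end{lem}

\begin{proof}
Write $\psi=\Gamma f$ and $\|f\|_\sigma=\|\Gamma f\|_2$. For
$V=V_y^a(\omega)$ we have
\begin{equation}\label{eq:comm}
\Gamma([V,f])=e^{-s\omega/4}V\psi-e^{s\omega/4}\psi V .
\end{equation}
Summing over the boundedly many frequencies gives
$\sum_{y,a}\|[V_y^a,f]\|_\sigma^2\le C\cE_s(\psi)$.

If $b$ acts on one site, then
$\|\sigma^{\pm1/4}b\sigma^{\mp1/4}\|\le C\|b\|$, because the terms of $H$
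commute. So left and right multiplication by $b$ have norm at most $C\|b\|$
for $\|\cdot\|_\sigma$. Every unitary $b$ at site $y$ is a combination, with
bounded coefficients, of a fixed finite set of words in the $V_y^a$. By the
Leibniz rule, $\|f-bfb^*\|_\sigma\le C\sum_a\|[V_y^a,f]\|_\sigma$. Averaging
over $b$, we find that $E_{\{y\}}$ has norm at most $C$ for
$\|\cdot\|_\sigma$ and that
$$ \|f-E_{\{y\}}f\|_\sigma\le C\sum_a\|[V_y^a,f]\|_\sigma .$$

Let $S=B_x(r_0+2)$. By \eqref{eq:incl} and \eqref{eq:range}, $\Gamma E_Sf$
lies in the range of $\Pi_{x,r_0}$. Telescoping over the sites of $S$,
$$ \|(1-\Pi_{x,r_0})\psi\|_2\le\|f-E_Sf\|_\sigma
\le C\sum_{y\in S}\sum_a\|[V_y^a,f]\|_\sigma .$$
Square this and sum over $x$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{theo:main}.}
By continuity we may assume that $\rho$ is invertible.

{\bf Proof of item 1.} On the strip $0\le{\rm Re}\,z\le1$ consider the
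bounded analytic function
$$ F(z)=\tr\Big(\sigma^{-z/8}\rho^{1/2+z/4}\sigma^{-z/8}\;
e^{-zZ_s}(\rho^{1/2})\Big). $$
On ${\rm Re}\,z=0$ we have $|F|\le1$ by the Cauchy--Schwarz inequality. For
$z=1+iy$, H\"older's inequality and Proposition \ref{prop:hyper} give
$$ |F(z)|\le\|\rho^{3/4}\|_{4/3}\,
\big\|e^{-Z_s}e^{-iyZ_s}\rho^{1/2}\big\|_{4,s}\le1 .$$
By the three lines theorem, $|F|\le1$ on the strip. Since $F(0)=1$, the real
number
$$ \frac{dF}{dz}(0)=\frac14D(\rho\|\sigma)
-\langle\rho^{1/2},Z_s\rho^{1/2}\rangle $$
is at most zero. Propositions \ref{prop:forms} and \ref{prop:hyper} give
$Z_s\le CQ_{r_0}$, and Lemma \ref{lem:davies} then yields \eqref{eq:lsi}.

{\bf Proof of item 2.} This implication is standard (Kastoryano and Temme
2013), and we include the computation. Diagonalize
$\rho=\sum_ip_i|i\rangle\langle i|$. For $V=V_x^a(\omega)$ and a pair
$(i,j)$, put $\mu=e^{-s\omega/2}p_j$ and $\nu=e^{s\omega/2}p_i$. We use
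$[H,V]=\omega V$ and symmetrize under $(\omega,i,j)\to(-\omega,j,i)$. This
gives
$$ -\tr\big[(\cL_s\rho)(\log\rho-\log\sigma)\big]
=\frac12\sum_{x,a,\omega}\gamma_s(\omega)e^{s\omega/2}
\sum_{i,j}|V_{ij}|^2(\mu-\nu)\log\frac\mu\nu .$$
Since $(\mu-\nu)\log(\mu/\nu)\ge4(\sqrt\mu-\sqrt\nu)^2$, the right side is at
least $4\cE_s(\rho^{1/2})$. The left side is minus the time derivative of the
relative entropy, so \eqref{eq:mlsi} follows from \eqref{eq:lsi}. Finally,
$D(\rho\|\sigma)\le\log\|\sigma^{-1}\|\le|\Lambda|(\log q+2\beta)$, and
Pinsker's inequality gives \eqref{eq:mix}.
{\hfill $\bullet$ \vspace{0.25cm}}

\noindent{\bf Proof of Theorem \ref{theo:double}.}
It suffices to check \eqref{eq:wsm} with a rate independent of $L$. We trace
out an annulus; related computations appear in Lucia, P\'erez-Garc\'\i a and
P\'erez-Hern\'andez (2023).

The left side of \eqref{eq:wsm} is at most $2\|O\|$, and it vanishes if
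$B_x(2r)=\Lambda$. So we may assume $r\ge2$ and $L\ge4r+2$. Let $F$ be the
set of edges with both endpoints in the annulus $B_x(2r)\setminus B_x(r)$.
Call an edge inner if it has an endpoint in $B_x(r)$, and outer if it has an
endpoint outside $B_x(2r)$. Then $O$ acts on inner edges and $Y$ on outer
edges. No star or plaquette contains edges of both kinds.

Let $\mathcal V$ and $\mathcal P$ be the sets of stars and of plaquettes
containing an edge of $F$. Each has at least $r^2$ elements. Each is
connected, if two elements are called adjacent when they share an edge of
$F$. Write $\sA_I=\prod_{v\in I}\sA_v$ and $\sB_J=\prod_{p\in J}\sB_p$. We
claim that for proper subsets $I\subsetneq\mathcal V$ and
$J\subsetneq\mathcal P$,
\begin{equation}\label{eq:peel}
E_F(\sA_I\sB_J)=|G|^{-|I|-|J|}.
\end{equation}

Indeed, $\sA_I$ is an average of $|G|^{|I|}$ gauge transformations, and
$\sB_J$ is diagonal. A transformation $(k_v)$ contributes to the partial
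trace only if it fixes some configuration on $F$. Then $k_v$ and $k_{v'}$ are
conjugate along each edge of $F$. As $k_v=1$ on $\mathcal V\setminus I$,
connectedness forces the transformation to be trivial. So
$E_F(\sA_I\sB_J)=|G|^{-|I|}E_F(\sB_J)$. If $J$ is not empty, some $p\in J$
shares an edge $e\in F$ with a plaquette outside $J$. The variable $z_e$ then
occurs only in the factor $\sB_p$, and averaging over it replaces this factor
by $|G|^{-1}$. Induction on $|J|$ proves \eqref{eq:peel}.

If $I$ or $J$ is not proper, we drop at most two of the commuting projections
and get $0\le E_F(\sA_I\sB_J)\le|G|^{2-|I|-|J|}$. Let $H_F$ be the part of
$H$ indexed by $\mathcal V$ and $\mathcal P$, and put
$$ \kappa=e^{s/2}-1,\qquad\theta=\frac{\kappa}{|G|+\kappa},\qquad
c=(1+\kappa/|G|)^{|\mathcal V|+|\mathcal P|}. $$
Expanding $e^{-sH_F}=\sum_{I,J}\kappa^{|I|+|J|}\sA_I\sB_J$, we obtain
$$ \|E_F(e^{-sH_F})-c\|\le
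c\,|G|^2\big(\theta^{|\mathcal V|}+\theta^{|\mathcal P|}\big)\le c\,\eta,
\qquad\eta=2|G|^2\theta^{r^2}. $$
The operator $H-H_F$ acts trivially on $F$ and commutes with $H_F$, hence
with $E_F(e^{-sH_F})$. Therefore
$$ c(1-\eta)e^{-s(H-H_F)}\le E_F(e^{-sH})\le c(1+\eta)e^{-s(H-H_F)} ,$$
and $e^{-s(H-H_F)}$ is the product of an inner and an outer operator.

Suppose that $\eta\le1/2$ and $0\le O\le1$. Then
$\tr(\sigma YO)/\tr(\sigma Y)$ is within a factor $(1+\eta)/(1-\eta)$ of a
number in $[0,1]$ that does not depend on $Y$. Comparing with $Y=1$, we see
that the left side of \eqref{eq:wsm} is at most $8\eta$. A general $O$ is a
combination of four positive operators of norm at most $\|O\|$. So
\eqref{eq:wsm} holds with the bound $32\eta\|O\|$, which is trivial when
$\eta>1/2$. Since $\theta$ stays away from $1$ for $s\le\beta$, this rate is
rapidly decreasing.
{\hfill $\bullet$ \vspace{0.25cm}}

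\section{Final discussion}

Theorem \ref{theo:main} also connects the spectral gap studied by Kastoryano
and Brand\~ao (2016) with the logarithmic Sobolev inequality. For
$B\subset\Lambda$, let $\cL_{s,B}$ and $\cE_{s,B}$ be obtained by restricting
the sums in \eqref{eq:davies} and \eqref{eq:form} to $x\in B$.

\begin{theo}\label{theo:gap}
Let $H$ be a commuting Hamiltonian. Suppose that, for every ball $B$ and
every $s\in[0,\beta]$, the form $\cE_{s,B}$ has no eigenvalue in $(0,g_0)$.
Then $H$ has weak spatial mixing on $[0,\beta]$. The conclusions of Theorem
\ref{theo:main} hold, with $\alpha$ depending on $g_0$ in place of $\delta$.
\end{theo}

\begin{proof}
Replacing $\gamma_s(\omega)e^{s\omega/2}$ by $1$ changes the forms by a
bounded factor. So we may assume that $\cE_{s,B}$ is the form of a finite
range Hamiltonian on $\cH$ with a uniform gap above its kernel, whose terms
are smooth in $s$ with bounded derivatives.

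Let $r\ge3$ and $B=B_x(2r-2)$. Let $\cF$ be the commutant of the
$V_y^a(\omega)$, $y\in B$. It is invariant under conjugation by powers of
$\sigma_s$, and
$$ \cA(\Lambda\setminus B_x(2r))\subset\cF\subset\cA(\Lambda\setminus B). $$
By \eqref{eq:comm}, the kernel of $\cE_{s,B}$ is $\Gamma_s\cF=\cF\phi_s$.

We apply the spectral flow theorem (Bachmann et al.\ 2012; Nachtergaele, Sims
and Young 2019, Section 6). For a uniformly gapped family of this kind, it
provides unitaries $\widehat U_s$ which map the kernel at $0$ onto the kernel
at $s$ and satisfy (LR).

For $O$ and $Y$ as in \eqref{eq:wsm}, let $\psi$ be the normalization of
$Y^{1/2}\phi_s$. Then $\widehat U_s^*\psi\in\cF\phi_0$, so its restriction to
$B$ is a fixed product state. By (LR), the number
$\langle\psi,O\psi\rangle=\tr(\sigma_sYO)/\tr(\sigma_sY)$ is within
$(1+r)^dw(r-2)\|O\|$ of a number independent of $Y$. Comparison with $Y=1$
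gives \eqref{eq:wsm}.
\end{proof}

For translation invariant models, the hypothesis of Theorem \ref{theo:main}
cannot be weakened. Define the mixing time as the least $t$ such that
$\|e^{t\cL_s}\rho-\sigma_s\|_1\le1/2$ for all states $\rho$.

\begin{theo}\label{theo:equiv}
Place a translation invariant commuting interaction on the tori
$(\Z/L\Z)^d$, $L\ge5$, with the sup-metric and with rates independent of
$L$. The following properties are equivalent, each being required uniformly
in $L$ and in $s\in[0,\beta]$.
\begin{enumerate}
\item Weak spatial mixing \eqref{eq:wsm}.
\item The logarithmic Sobolev inequality \eqref{eq:lsi}.
\item The modified logarithmic Sobolev inequality \eqref{eq:mlsi}.
\item The mixing time is $O(\log L)$.
\item The mixing time is $O(L^a)$ for some $a<1$.
\end{enumerate}
\end{theo}

\begin{proof}
By Section 5, each of the first four items implies the next. To return from
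item 5 to item 1 we follow Cubitt et al.\ (2015). Take $O$ and $Y$ as in
\eqref{eq:wsm}. We may assume $r\ge3$ and $L\ge4r+2$. Put $B=B_x(2r-2)$.

The generator $\cL_{s,B}$ acts inside $B_x(2r)$ and annihilates $\sigma_s$.
It therefore annihilates the marginal on $B_x(2r)$ of the state proportional
to $Y^{1/2}\sigma_sY^{1/2}$. Put this marginal in the torus of side $4r+2$,
and tensor it with any state on the remaining sites. The resulting state
$\rho$ satisfies $\cL_{s,B}\rho=0$ and
$\tr(\rho O)=\tr(\sigma_sYO)/\tr(\sigma_sY)$.

On the small torus we use the quasi-locality of finite range Lindblad
evolutions (Barthel and Kliesch 2012). It gives a constant $c>0$ such that,
for $t=cr$,
$$ \big|\tr\big(O\,e^{t\cL_s}\rho\big)-\tr\big(O\,e^{t\cL_{s,B}}\rho\big)\big|
\le Ce^{-cr}\|O\| .$$
The second trace equals $\tr(\rho O)$. Trace distances between states are at
least halved in each mixing time. So by item 5 the first trace is within
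$C\exp(-r^{1-a}/C)\|O\|$ of the Gibbs expectation of $O$ on the small torus.
This expectation does not depend on $Y$, and comparison with $Y=1$ proves
item 1.
\end{proof}

Our method has two limitations. The hypotheses of Theorems \ref{theo:main}
and \ref{theo:gap} concern the whole interval $[0,\beta]$, because the
cooling dynamics passes through all higher temperatures. We do not prove that
mixing, or a gap, at a single temperature is sufficient. This restriction
costs nothing in Theorem \ref{theo:double}. Moreover, commutativity is what
makes the projections $\Pi_{x,r}$ and the channels $\Psi_{x,r}$ strictly
local, and we make no claim for non-commuting Hamiltonians.

\end{document}
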